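\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Vertex enumeration]{Vertex enumeration - from Betti numbers to cup products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map from a finite simplicial complex of maximum vertex degree $L$ to a space with no homotopy above dimension $q$ factors, up to homotopy, through a complex of dimension at most $C_q \log^2 (2L).$ Hence long cup products of classes of bounded degree force superpolynomially many vertices. For instance, every triangulation of a closed aspherical or symplectic $m$-manifold has a vertex with at least $e^{c\sqrt{m}}$ neighbors.

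We also construct triangulations of $\R P^m$ and $\C P^m$ with $e^{O(\sqrt{m})}$ vertices. So the factorization theorem is optimal up to the value of $C_q,$ and the vertex-minimal triangulations of both real and complex projective space have $e^{\Theta(\sqrt{m})}$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

How does the topology of a manifold constrain the face numbers of its triangulations? In \cite{Sw} Swartz showed that the face ring carries inequalities from spheres over to manifolds, with correction terms given by the Betti numbers. That line of work has been very successful. Novik and Swartz reduced Kalai's manifold $g$-conjecture to the Lefschetz property for spheres \cite{NS}, which was then established by Adiprasito \cite{Ad} and by Papadakis and Petrotou \cite{PP}. But Swartz also pointed out what such a theory leaves untouched. It does not see the product structure of cohomology, nor the characteristic classes.

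The difficulty already appears with $f_0$ and the most familiar manifolds. Let $\mu(M)$ be the least number of vertices in a triangulation of $M.$ Arnoux and Marin \cite{AM} used cup products to bound $\mu(\R P^m)$ and $\mu(\C P^m)$ from below by quadratic functions of $m.$ Govc, Marzantowicz and Pave\v{s}i\'c \cite{GMP} obtained bounds of this type for arbitrary cup products, and so for the torus $\TT^m.$ On the other side, the standard triangulations of these spaces have exponentially many vertices. See \cite{Ku} for $\R P^m,$ \cite{KL} for $\TT^m,$ and \cite{Sa} for $\C P^m.$

For real projective space the gap has recently become much smaller. Adiprasito, Avvakumov and Karasev \cite{AAK} found triangulations with $e^{O(\sqrt{m}\log m)}$ vertices, and Frankl, Pach and P\'alv\"olgyi \cite{FPP} lowered this to $e^{O(\sqrt{m \log m})}.$ Then Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} proved that $\mu(\R P^m) \ge e^{c \sqrt{m}}.$ They pass to the double cover and apply a topological version of the Figiel--Lindenstrauss--Milman inequality for complexes with a free involution. As far as we know, for $\C P^m$ the best bounds have remained quadratic from below and exponential from above.

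In Section \ref{inequalities} we show that the phenomenon found in \cite{FHMNV} is a general one, which needs neither an involution nor a fundamental group. The main result, Theorem \ref{factor}, says that if every vertex of $\Delta$ has at most $L$ neighbors, then any map from $\Delta$ to a space with no homotopy above dimension $q$ factors up to homotopy through a complex of dimension at most $C_q \log^2(2L).$ Consequently, a nonzero class of degree $m$ which is built from classes of bounded degree, by products or by any other cohomology operations, forces $L \ge e^{c\sqrt{m}}.$ This covers complex and quaternionic projective spaces, tori, all closed aspherical manifolds, all closed symplectic manifolds, and all complex projective varieties. It applies equally to polynomials in characteristic classes of bounded degree. Note that the bound is on the size of a single vertex link, so it cannot be escaped by passing to a triangulation with more vertices.

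Section \ref{constructions} contains the matching constructions. We triangulate both $\R P^m$ and $\C P^m$ with $e^{O(\sqrt{m})}$ vertices (Theorem \ref{construction}). Together the two sections give
$$\log \mu(\R P^m) = \Theta(\sqrt{m}) \qquad \mbox{and} \qquad \log \mu(\C P^m) = \Theta(\sqrt{m}).$$
Of the four bounds contained in this statement, the lower bound for $\R P^m$ is the theorem of \cite{FHMNV}. We believe the other three to be new.

We do not determine the growth of $\mu(\TT^m)$ or $\mu(\HH P^m),$ and we have made no attempt to optimize constants. The proofs use only standard algebraic topology and the two classical theorems quoted in the next section.

\section{Notations and conventions}

Throughout, $\Delta$ is a finite connected simplicial complex with vertex set $V$ and $n = |V| \ge 2.$ It need not be pure. The {\it degree} of a vertex is its number of neighbors, and $L = L(\Delta)$ is the maximum degree. So $1 \le L < n.$ We write $\dist(u,v)$ for distance in the graph of $\Delta.$ Logarithms are natural.

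Let
$$\Sigma = \Big\{p \in \R^V : p_v \ge 0 \mbox{ for all } v, \ \sum_v p_v = 1\Big\},$$
and let $\Sigma^\circ$ be its relative interior. We regard a point of $\Sigma$ as a probability distribution on $V.$ The {\it support} of a vector, $\supp p,$ is the set of its nonzero coordinates. The geometric realization of $\Delta$ is $|\Delta| = \{p \in \Sigma: \supp p \in \Delta\},$ and $\Delta$ is a {\it triangulation} of any space homeomorphic to $|\Delta|.$

For $q \ge 1,$ a {\it $q$-type} is a path connected space $X$ such that $\pi_i(X) = 0$ for all $i > q.$ Aspherical spaces are $1$-types. A finite product of Eilenberg--MacLane spaces $K(G,i)$ with $1 \le i \le q$ is a $q$-type. A map $f:|\Delta| \to X$ {\it factors through dimension $k$} if it is homotopic to a composition $|\Delta| \to W \to X,$ where $W$ is a finite CW complex of dimension at most $k.$ In that case $f^*$ vanishes on cohomology in all degrees greater than $k,$ for all coefficients.

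\begin{thm} \cite[\S 3]{Mi} \label{morse}
Let $\Phi$ be a smooth function on a manifold without boundary. Suppose that its critical points are nondegenerate and its sublevel sets are compact. If $a$ is a regular value, then $\{\Phi \le a\}$ is homotopy equivalent to a finite CW complex with one $k$-cell for each critical point of index $k$ in $\{\Phi \le a\}.$
\end{thm}

\begin{thm} (See, for instance, \cite[\S 12]{Bj}.) \label{regular}
A finite regular CW complex is homeomorphic to the order complex of its poset of closed cells.
\end{thm}

Let $\{C_a\}$ be a finite cover of a space. For a nonempty set $I$ of indices put $C_I = \bigcap_{a \in I} C_a.$ The {\it nerve} of the cover is the simplicial complex whose nonempty faces are the sets $I$ with $C_I \neq \emptyset.$ Our triangulations will be nerves.

\begin{cor} \label{nerve}
Let $\{C_a\}$ be a finite closed cover of a compact Hausdorff space $M,$ and let $e$ be an integer. Suppose that every nonempty $C_I$ is a closed ball of dimension $e+1-|I|$ whose boundary is $\bigcup_{a \notin I} C_{I \cup \{a\}}.$ Then the nerve is a triangulation of $M.$
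\end{cor}

\begin{proof}
A point is in the interior of the ball $C_I$ exactly when $I$ is the set of all $a$ such that $C_a$ contains it. So the interiors partition $M,$ and the boundary of each ball is a union of balls of smaller dimension. Thus the $C_I$ are the closed cells of a regular CW structure. Also, $C_{I'} \subseteq C_I$ if and only if $I \subseteq I'.$ Hence the order complex of the poset of cells is the barycentric subdivision of the nerve.
\end{proof}

\section{Inequalities} \label{inequalities}

We begin by recalling the two kinds of lower bounds mentioned in the introduction. Neither is used in our proofs.

\begin{thm} \cite{AM}, \cite{GMP}
Both $\mu(\R P^m)$ and $\mu(\TT^m)$ are at least $\binom{m+2}{2},$ and $\mu(\C P^m) \ge (m+1)^2.$
\end{thm}

\begin{thm} \cite{FHMNV} \label{frick}
There is a constant $c>0$ such that $\mu(\R P^m) \ge e^{c \sqrt{m}}$ for all sufficiently large $m.$
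\end{thm}

Theorem \ref{frick} bounds a dimension by the square of the logarithm of a number of vertices. It is what suggested the following statement. Set
$$C_q = 85\,(q+2)^4\,(q+2)!.$$

\begin{thm} \label{factor}
Every map from $|\Delta|$ to a $q$-type factors through dimension $C_q \log^2 (2L).$
\end{thm}

The proof compares $|\Delta|$ with a larger subset $Y$ of $\Sigma.$ It consists of the distributions for which a small random sample is usually a face. We show first that $Y$ is small enough for maps to a $q$-type to extend over it, and then that it is large enough for $|\Delta|$ to be compressed inside it.

Fix $q$ and put $r = q+2.$ For $\sigma \subseteq V,$ $j \ge 0$ and $p \in \Sigma,$ define
$$N_j(\sigma,p) = \sum_{\substack{(v_1,\dots,v_j) \in V^j \\ \sigma \cup \{v_1,\dots,v_j\} \notin \Delta}} p_{v_1} \cdots p_{v_j}.$$
This is the probability that $\sigma$ together with $j$ independent samples from $p$ is not a face. It lies in $[0,1],$ it equals $1$ if $\sigma \notin \Delta,$ and
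\begin{equation} \label{average}
N_{j+1}(\sigma,p) = \sum_{v} p_v N_j(\sigma \cup \{v\},p).
\end{equation}
Let $N(p) = N_r(\emptyset,p)$ and
$$Y = \Big\{p \in \Sigma: N(p) \le \frac{1}{2 \cdot r!}\Big\}.$$
Since $N$ vanishes on $|\Delta|,$ we have $|\Delta| \subseteq Y.$

The next proof uses cones with randomly chosen apexes. The same device is used to prove that the simplex is a coboundary expander \cite{LM}, \cite{Gr2}.

\begin{prop} \label{extend}
Let $X$ be a $q$-type and $f:|\Delta| \to X$ a map. Then there is a map $F:Y \to X$ whose restriction to $|\Delta|$ is homotopic to $f.$
\end{prop}

\begin{proof}
Fix $0 < \delta < 1/(2r \cdot r!).$ Take an iterated barycentric subdivision of $\Sigma$ so fine that each of the finitely many functions $N_j(\sigma,\cdot),$ $j \le r,$ varies by at most $\delta$ on every simplex. Let $\cY$ consist of the simplices which meet $Y$ and all of their faces. Then $\cY$ covers $Y,$ it contains a subdivision $\Delta'$ of $\Delta,$ and $N \le 1/(2 \cdot r!) + \delta$ on all of its simplices. Write $p_\tau$ for the barycenter of a nonempty simplex $\tau \in \cY.$

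For each $\tau \in \cY$ of dimension $j \le q+1 = r-1$ we choose a vertex $z(\tau) \in \supp p_\tau,$ by induction on $j.$ A {\it flag} of $\tau$ is a chain $\phi = (\tau_0 \subset \dots \subset \tau_j = \tau)$ with $\dim \tau_i = i.$ Put $z(\phi) = \{z(\tau_0), \dots, z(\tau_j)\}.$ We will arrange that
\begin{equation} \label{invariant}
E(\tau) := \sum_{\phi} N_{r-1-j}(z(\phi),p_\tau) \le (j+1)! \Big( \frac{1}{2 \cdot r!} + (j+1) \delta \Big),
\end{equation}
where the sum is over the $(j+1)!$ flags of $\tau.$

Suppose $z$ has been defined on the proper faces of $\tau,$ and draw $z(\tau)$ at random from $p_\tau.$ If $j=0,$ then by (\ref{average}) the expected value of $E(\tau)$ is $N(p_\tau),$ which satisfies the required bound. If $j \ge 1,$ the expected value is
$$\sum_{\tau'} \sum_{\phi'} N_{r-j}(z(\phi'),p_\tau) \le \sum_{\tau'} \big(E(\tau') + j!\,\delta\big).$$
Here $\tau'$ runs over the $j+1$ facets of $\tau$ and $\phi'$ over the flags of $\tau',$ and the inequality comes from replacing $p_\tau$ with $p_{\tau'}.$ By induction this is at most the right-hand side of (\ref{invariant}). So some choice of $z(\tau)$ in the support of $p_\tau$ satisfies (\ref{invariant}).

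The right-hand side of (\ref{invariant}) is less than one. Hence every $z(\phi)$ is a face of $\Delta.$ For the simplices $\tau \in \Delta'$ of dimension greater than $q+1,$ let $z(\tau)$ be any element of $\supp p_\tau.$ If $\tau \in \Delta',$ then $z$ sends all of the faces of $\tau$ into $\supp p_\tau,$ which is a face of $\Delta.$

Let $\cY'$ be the union of $\Delta'$ and the $(q+1)$-skeleton of $\cY.$ We have shown that $z$ defines a simplicial map $g$ from the barycentric subdivision of $\cY'$ to $\Delta.$ For $p \in |\Delta|$ we have $\supp g(p) \subseteq \supp p.$ So on $|\Delta|$ the map $g$ is homotopic to the identity along straight lines. Every simplex of $\cY$ which is not in $\cY'$ has dimension at least $q+2,$ and $\pi_i(X) = 0$ for $i \ge q+1.$ Therefore $f \circ g$ extends over $\cY,$ one simplex at a time. Let $F$ be the restriction of this extension to $Y.$
\end{proof}

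To compress $|\Delta|$ we bound the indices of a Morse function, as in the Andreotti--Frankel proof of the Lefschetz hyperplane theorem \cite[\S 7]{Mi}. Our function is an energy minus an entropy, of the kind that is familiar from mean-field approximation. See, for instance, \cite{CD}.

\begin{prop} \label{compress}
The inclusion of $|\Delta|$ in $Y$ factors through dimension $C_q \log^2(2L).$
\end{prop}

\begin{proof}
Put $\lambda = \log (2L)$ and $\beta = 10 \lambda \cdot r!.$ For $p \in \Sigma$ let
$$D(p) = \sum_{u,v} p_u p_v \dist(u,v), \qquad H(p) = -\sum_v p_v \log p_v.$$

Step 1: The entropy is controlled by $D.$ Given $p,$ by averaging there is a vertex $o$ such that
\begin{equation} \label{center}
\sum_v p_v \dist(o,v) \le D(p).
\end{equation}
At most $L^k$ vertices are at distance $k$ from $o.$ So $\sum_v e^{-\lambda \dist(o,v)} \le \sum_{k \ge 0} 2^{-k} = 2.$ By concavity of the logarithm,
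$$H(p) - \lambda \sum_v p_v \dist(o,v) = \sum_{v \in \supp p} p_v \log \frac{e^{-\lambda \dist(o,v)}}{p_v} \le \log 2 \le \lambda.$$
Hence
\begin{equation} \label{entropy}
0 \le H(p) \le \lambda + \lambda D(p).
\end{equation}

Step 2: The Morse function. Let $b$ be the barycenter of $\Sigma,$ and define $\iota_t:|\Delta| \to \Sigma$ by $\iota_t(p) = (1-t)p + tb.$ On $|\Delta|$ we have $N=0$ and $D \le 1.$ So we can fix $t>0$ small enough that $\iota_{t'}$ maps into $Y$ for all $0 \le t' \le t,$ and $\beta N + 2\lambda D \le 9\lambda/4$ on the image of $\iota_t.$ This image is a compact subset of $\Sigma^\circ.$ Fix $\eta>0$ so that $-\eta \sum_v \log p_v \le \lambda/4$ on it. Now define $\Phi:\Sigma^\circ \to \R$ by
$$\Phi(p) = \beta N(p) + 2 \lambda D(p) - H(p) - \eta \sum_v \log p_v + \sum_v w_v p_v.$$
Here $|w_v| \le \lambda/4,$ and $w$ is chosen so that all of the critical points of $\Phi$ are nondegenerate. By Sard's theorem, applied to the gradient of the other terms, almost every $w$ will do.

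The term involving $\eta$ is nonnegative and tends to infinity at the boundary of $\Sigma,$ while the other terms are bounded. So the sublevel sets of $\Phi$ are compact. Choose a regular value $a$ with $3 \lambda < a < 7\lambda/2,$ and let $Z = \{\Phi \le a\}.$ On the image of $\iota_t$ we have $\Phi \le 11\lambda/4,$ so $Z$ contains this image. On the other hand, (\ref{entropy}) shows that on $Z,$
$$\beta N + \lambda D \le a + \lambda + \lambda/4 < 5 \lambda.$$
Therefore
\begin{equation} \label{on Z}
N \le \frac{1}{2 \cdot r!} \quad \mbox{and} \quad D \le 5 \quad \mbox{on } Z.
\end{equation}
In particular, $Z \subseteq Y.$ Thus the inclusion $\iota_0$ of $|\Delta|$ in $Y$ is homotopic to a map $\iota_t$ which passes through $Z.$ By Theorem \ref{morse} it remains to bound the index of a critical point $p \in Z.$

Step 3: The index. Let $\xi$ be a tangent vector to $\Sigma^\circ,$ so that $\sum_v \xi_v = 0,$ and write $\xi_v = \sqrt{p_v}\, y_v.$ We compute second derivatives at $p$ along the line in the direction $\xi.$ That of $-H$ is $\sum_v \xi_v^2/p_v = |y|^2.$ That of the term involving $\eta$ is nonnegative. That of $N$ is
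$$r(r-1) \sum_{u,v} \xi_u \xi_v N_{r-2}(\{u,v\},p).$$
Finally, let $o$ be as in (\ref{center}) and put
$$\rho(u,v) = \dist(u,v) - \dist(o,u) - \dist(o,v).$$
Since $\sum_v \xi_v = 0,$ the second derivative of $D$ is
$$2 \sum_{u,v} \xi_u \xi_v \dist(u,v) = 2 \sum_{u,v} \xi_u \xi_v \rho(u,v).$$
So the Hessian of $\Phi$ evaluated at $\xi$ is at least $|y|^2 + y^{\mathsf T} G y,$ where $G$ is the symmetric matrix with entries
$$G_{uv} = \sqrt{p_u p_v}\, \big( \beta r(r-1) N_{r-2}(\{u,v\},p) + 4 \lambda \rho(u,v) \big).$$
If the Hessian is negative definite on a subspace of dimension $k,$ then $G$ has at least $k$ eigenvalues less than $-1.$ Hence $k \le \|G\|^2,$ where $\|G\|^2 = \sum_{u,v} G_{uv}^2$ is the sum of the squares of the eigenvalues.

Since $0 \le N_{r-2} \le 1,$ equation (\ref{average}) gives
$$\sum_{u,v} p_u p_v N_{r-2}(\{u,v\},p)^2 \le N(p).$$
By the triangle inequality $|\rho(u,v)|$ is at most $2\dist(o,u),$ and also at most $2 \dist(o,v).$ So (\ref{center}) gives
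$$\sum_{u,v} p_u p_v \rho(u,v)^2 \le 4 \sum_{u,v} p_u p_v \dist(o,u) \dist(o,v) \le 4 D(p)^2.$$
Using (\ref{on Z}) and $r \ge 3$ we obtain
\begin{align*}
\|G\| &\le \beta r^2 \sqrt{N(p)} + 8 \lambda D(p) \\
&\le 10 \lambda r^2 \sqrt{r!/2} + 40 \lambda \ \le \ 13 \lambda r^2 \sqrt{r!/2}.
\end{align*}
Therefore $k \le 85\, r^4\, r!\, \lambda^2 = C_q \log^2(2L).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
By Proposition \ref{extend} the given map is homotopic to the inclusion of $|\Delta|$ in $Y$ followed by $F.$ Now apply Proposition \ref{compress}.
\end{proof}

We turn to applications. Put $c_q = 1/(2 \sqrt{C_q}).$ If $|\Delta|$ is not contractible, then $L \ge 2$ and $2L \le L^2.$ So in this case
\begin{equation} \label{solve}
m \le C_q \log^2(2L) \quad \mbox{implies} \quad n > L \ge e^{c_q \sqrt{m}}.
\end{equation}

\begin{thm} \label{cup}
Let $R$ be a commutative ring, and let $x_1, \dots, x_k \in H^*(\Delta;R)$ be classes of degrees between $1$ and $q.$ Suppose that a nonzero class of degree $m \ge 1$ can be obtained from the $x_i$ by linear combinations, cup products and cohomology operations. Then $\Delta$ has a vertex with at least $e^{c_q \sqrt{m}}$ neighbors.
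\end{thm}

\begin{proof}
The $x_i$ define a map $f$ from $|\Delta|$ to the $q$-type $\prod_i K(R,\deg x_i).$ The image of $f^*$ contains the $x_i,$ and by naturality it contains the given class. So $f$ does not factor through any dimension less than $m.$ Apply Theorem \ref{factor} and (\ref{solve}).
\end{proof}

\begin{cor} \label{examples}
Suppose $|\Delta|$ is homotopy equivalent to a space $M$ of real dimension $m \ge 1.$ Then $\Delta$ has a vertex with at least $e^{c_q \sqrt{m}}$ neighbors in each of the following cases.
\begin{enumerate}
\item[(a)] $q=1,$ and $M$ is a real projective space or a closed aspherical manifold, such as a torus or a closed hyperbolic manifold.
\item[(b)] $q=2,$ and $M$ is a closed symplectic manifold or an irreducible complex projective variety, such as a complex projective space.
\item[(c)] $q=4,$ and $M$ is a quaternionic projective space.
\item[(d)] $M$ is a product of spheres of dimensions between $1$ and $q.$
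\item[(e)] $M$ is a closed smooth manifold with a nonzero Stiefel--Whitney, Pontryagin or Chern number which only involves classes of degree at most $q.$
\end{enumerate}
\end{cor}

\begin{proof}
If $M$ is aspherical, apply Theorem \ref{factor} to a homotopy equivalence $|\Delta| \to M$ and use $H^m(M;\Z/2) \neq 0.$ In the other cases a nonzero class of degree $m$ is a product of classes of degree at most $q.$ In (b) it is the top power of the symplectic class or of the hyperplane class.
\end{proof}

The argument for (a) also covers every closed manifold whose fundamental class has nonzero image in the homology of its fundamental group, that is, every essential manifold in the sense of Gromov \cite{Gr1}. Since only the homotopy type of $\Delta$ matters, these results are also lower bounds for the covering type of Karoubi and Weibel \cite{KW}.

Theorem \ref{factor} says more than the vanishing of cohomology classes. Here is one example.

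\begin{cor}
Every complex line bundle over $|\Delta|$ has a family of at most $1 + \frac{1}{2} C_2 \log^2(2L)$ sections with no common zero. For real line bundles $1 + C_1 \log^2(2L)$ sections suffice.
\end{cor}

\begin{proof}
A complex line bundle is the pullback of the hyperplane bundle by a map to the $2$-type $\C P^\infty.$ If this map factors through dimension $k,$ then by cellular approximation it is homotopic to a map into $\C P^{\lfloor k/2 \rfloor}.$ Pull back the homogeneous coordinates. In the real case use $\R P^\infty.$
\end{proof}

The constant $C_q$ must depend on $q,$ as the boundary of the $(q+1)$-simplex shows. However, the factorial in our value enters only through the number of flags in Proposition \ref{extend}.

\begin{prob}
Does Theorem \ref{factor} hold with a constant which is polynomial in $q$?
\end{prob}

\section{Constructions} \label{constructions}

The goal of this section is to show that the exponent $\sqrt{m}$ is the correct one for projective spaces.

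\begin{thm} \label{construction}
For every $m \ge 1,$
$$\mu(\R P^m) \le 2^{14 \sqrt{m+1}} \qquad \mbox{and} \qquad \mu(\C P^m) \le 2^{26 \sqrt{m+1}}.$$
\end{thm}

We take from \cite{AAK} the idea of attaching a small set of coordinates to each vertex, in such a way that the sets which have to be compared overlap. There the sets come from one partition of the coordinates into blocks, and this is the source of the logarithms in \cite{AAK} and \cite{FPP}. We use a binary tree instead. It encodes the alternating $\ell_1$- and $\ell_\infty$-sums which show that the Figiel--Lindenstrauss--Milman inequality is sharp \cite{FLM}. In order to treat the complex case we work with the dual cell decomposition, and subdivide the moduli and the phases of the coordinates separately.

Let $J = \{0,\dots,m\}.$ Let $h$ be the least integer such that $4^h \ge m+1,$ and put $s = 2^h.$ So $s < 2 \sqrt{m+1}.$ Consider the complete rooted binary tree whose leaves have depth $2h,$ and identify $J$ with a subset of its leaves. An {\it even subtree} is a subtree which contains the root, both children of each of its internal nodes of even depth, and exactly one child of each of its internal nodes of odd depth. An {\it odd subtree} is defined by exchanging the two parities.

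Let $\cA$ and $\cB$ be the families of leaf sets of the even and of the odd subtrees. Every member of either family has $s$ elements, and each family covers the leaves. An even subtree is determined by $2 + 4 + \dots + s$ binary choices, and an odd subtree by $1 + 2 + \dots + s/2.$ Hence $|\cA| \cdot |\cB| \le 2^{3s}.$ For $x \in \R^J$ and a set $A$ of leaves, write $x(A) = \sum_{j \in A \cap J} x_j.$

\begin{lem} \label{tree}
Let $x \in \R^J$ be nonnegative and nonzero. Suppose that $A$ maximizes $x(A)$ over $\cA$ and $B$ maximizes $x(B)$ over $\cB.$ Then $A \cap B$ meets $\supp x.$
\end{lem}

\begin{proof}
Call a node positive if it, or some leaf below it, is in $\supp x.$ The root is positive and lies in both subtrees. Suppose a positive internal node lies in both subtrees. One of the subtrees contains both of its children, and the other contains exactly one. That child is positive. Otherwise we could increase the sum by switching to the other child and continuing through an element of $\supp x.$ So a positive child lies in both subtrees. Repeating this we arrive at the desired leaf.
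\end{proof}

A {\it label} is a triple $\alpha = (A,B,T)$ with $A \in \cA,$ $B \in \cB$ and $\emptyset \neq T \subseteq (A \cup B) \cap J.$ We write $T_\alpha = T.$ Note that $|T_\alpha| \le 2s$ and that there are at most $2^{5s}$ labels. To each label we associate the linear form
$$\ell_\alpha(x) = x(A \cap T) + x(B \cap T).$$
Its coefficients are positive integers on $T_\alpha$ and zero elsewhere. Given positive numbers $c_\alpha,$ let
$$\Gamma = \Big\{x \in \R^J: x \ge 0, \ \max_\alpha \ell_\alpha(x)/c_\alpha = 1 \Big\}.$$
This is a compact set which meets every ray in the nonnegative orthant exactly once. A label $\alpha$ is {\it active} at $x \in \Gamma$ if $\ell_\alpha(x) = c_\alpha.$

\begin{lem} \label{moduli}
The numbers $c_\alpha$ can be chosen so that the following hold at every $x \in \Gamma.$
\begin{enumerate}
\item[(a)] If $\alpha$ is active, then $T_\alpha \subseteq \supp x.$
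\item[(b)] The forms $\ell_\alpha$ of the active labels are linearly independent.
\item[(c)] If $\alpha$ and $\alpha'$ are active, then $T_\alpha \cap T_{\alpha'} \neq \emptyset.$
\end{enumerate}
\end{lem}

\begin{proof}
For $\varepsilon>0$ choose numbers $c_\alpha$ which are linearly independent over $\Q$ and satisfy
$$1 + \varepsilon |T_\alpha| < c_\alpha < 1 + \varepsilon (|T_\alpha|+1).$$
Suppose $\alpha = (A,B,T)$ is active and $x_j = 0$ for some $j \in T.$ As $\ell_\alpha(x) > 0,$ we have $T \neq \{j\}.$ The label $\alpha' = (A,B,T - \{j\})$ then satisfies $\ell_{\alpha'}(x) = c_\alpha > c_{\alpha'},$ which is impossible. This proves (a). The forms have integer coefficients. So a dependence among the active forms would give a rational dependence among the $c_\alpha.$ This proves (b).

We claim that (c) holds once $\varepsilon$ is small. If not, there are labels $\alpha = (A,B,T)$ and $\alpha' = (A',B',T')$ with $T \cap T' = \emptyset$ which are active at a common point for a sequence of values of $\varepsilon$ tending to zero. These points are bounded. A limit point $x \ge 0$ satisfies
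$$\ell_\alpha(x) = \ell_{\alpha'}(x) = \max_\gamma \ell_\gamma(x) = 1.$$
So $x \neq 0.$ The maximum over all labels $\gamma$ equals the maximum of $x(\cdot)$ over $\cA$ plus its maximum over $\cB.$ It follows that $A,A',B$ and $B'$ are all maximizers, that $T$ contains $(A \cup B) \cap \supp x,$ and that $T'$ contains $(A' \cup B') \cap \supp x.$ Lemma \ref{tree}, applied to $A$ and $B',$ now produces an element of $T \cap T',$ a contradiction.
\end{proof}

Fix such numbers $c_\alpha,$ and let $\F$ be $\R$ or $\C.$ For $z \in \F^J$ write $|z| = (|z_j|)_{j \in J}.$ Then $\F P^m$ is the quotient of $\{z \in \F^J: |z| \in \Gamma\}$ by the scalars of modulus one. When $z_j \neq 0$ we write $z_j = |z_j| e^{2 \pi i \theta_j},$ with $\theta_j \in \R/\Z.$

For each label choose an element $t_\alpha \in T_\alpha,$ and put $U_\alpha = T_\alpha - \{t_\alpha\}.$ For a vector $\theta$ with entries in $\R$ or $\R/\Z,$ indexed by a set containing $T_\alpha,$ define
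$$\pi_\alpha(\theta) = (\theta_j - \theta_{t_\alpha})_{j \in U_\alpha}.$$
By Lemma \ref{moduli}(a), $\pi_\alpha(\theta)$ is a well-defined continuous function on the closed subset of $\F P^m$ where $\alpha$ is active. We divide its range into {\it tiles}. If $\F = \R,$ the range is the finite set $\{0,\frac{1}{2}\}^{U_\alpha},$ and each of its points $a$ is a tile.

If $\F = \C,$ the range is the torus $(\R/\Z)^{U_\alpha},$ and the tiles are slightly perturbed cubes. There is one for each $a \in (\frac{1}{16}\Z/\Z)^{U_\alpha}.$ Choose weights $w_{\alpha,a} \in (0,\frac{1}{256}),$ one for each pair $(\alpha,a),$ which together with $1$ are linearly independent over $\Q.$ For a point $\tilde{a} \in (\frac{1}{16}\Z)^{U_\alpha}$ lying over $a$ define a function on $\R^{U_\alpha}$ by
$$g_{\alpha,\tilde{a}}(y) = \sum_{j \in U_\alpha} (y_j - \tilde{a}_j)^2 + w_{\alpha,a}.$$
The {\it lifted tile} of $\tilde{a}$ is the set where $g_{\alpha,\tilde{a}} \le g_{\alpha,\tilde{b}}$ for all $\tilde{b}.$ These inequalities are affine in $y.$ Comparing $\tilde{a}$ with its two neighbors in the $j$-th direction shows that on its lifted tile,
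\begin{equation} \label{small}
|y_j - \tilde{a}_j| < \frac{1}{16} \quad \mbox{for all } j \in U_\alpha.
\end{equation}
So the lifted tiles are convex polytopes which form a locally finite $\Z^{U_\alpha}$-periodic cover of $\R^{U_\alpha},$ and two of them lying over the same $a$ are disjoint. Their images in the torus are the tiles.

For either field, let $C_{(\alpha,a)}$ be the set of points of $\F P^m$ at which $\alpha$ is active and $\pi_\alpha(\theta)$ lies in the tile $a.$ These closed sets cover $\F P^m.$

\begin{prop} \label{cells}
Let $e$ be the real dimension of $\F P^m.$ Then the cover $\{C_{(\alpha,a)}\}$ satisfies the hypothesis of Corollary \ref{nerve}.
\end{prop}

\begin{proof}
Let $I$ be a nonempty set of pairs $(\alpha,a)$ with $C_I \neq \emptyset.$ Let $\Lambda$ be the set of labels which occur in $I,$ and put $S = \bigcup_{\alpha \in \Lambda} T_\alpha.$ Fix $\alpha_0 \in \Lambda$ and let $t = t_{\alpha_0}.$ By Lemma \ref{moduli}(a) the coordinates indexed by $S$ do not vanish on $C_I.$ So each point of $C_I$ has a unique representative $z$ with $|z| \in \Gamma$ and $\theta_t = 0.$ We describe it by the moduli $x_j = |z_j|$ for $j \in S,$ the coordinates $z_j$ for $j \notin S,$ and the phases $\theta_j$ for $j \in S.$ In these coordinates
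$$C_I \cong P \times Q.$$
Here $P \subseteq \R^S \times \F^{J - S}$ is defined by $x_j \ge 0$ and
$$\ell_\alpha(|z|) = c_\alpha \ \mbox{ for } \alpha \in \Lambda, \qquad \ell_\gamma(|z|) \le c_\gamma \ \mbox{ for } \gamma \notin \Lambda.$$
The set $Q$ consists of the phase vectors $(\theta_j)_{j \in S}$ with $\theta_t = 0$ such that $\pi_\alpha(\theta)$ is in the tile $a$ for every $(\alpha,a) \in I.$ We examine the two factors in turn.

Step 1: The factor $P.$ The equations only involve the $x_j$ with $j \in S,$ so they are linear. By Lemma \ref{moduli}(b) they define an affine subspace of dimension
\begin{equation} \label{dim P}
|S| - |\Lambda| + (m+1-|S|) \dim_\R \F.
\end{equation}
Each $\ell_\gamma(|z|)$ is a convex function of our coordinates, since $\ell_\gamma$ has nonnegative coefficients. Hence $P$ is a compact convex subset of this subspace. By Lemma \ref{moduli}(a) the inequalities $x_j \ge 0$ are strict on $P.$ So a point of $P$ at which no label outside $\Lambda$ is active is an interior point.

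Now take any point of $P.$ The active forms are independent, and they only involve nonzero moduli. By changing these moduli slightly we can therefore vary the active forms independently of one another. Keep those in $\Lambda$ fixed. Decreasing all of the others leads to an interior point, while increasing one of them leads out of $P.$ Thus $P$ is a ball of dimension (\ref{dim P}), and its boundary is exactly the set where some label outside $\Lambda$ is active.

Step 2: The factor $Q$ when $\F = \R.$ The tiles of one label are disjoint, so $|I| = |\Lambda|.$ The tiles prescribe the differences of the phases within each $T_\alpha,$ $\alpha \in \Lambda.$ By Lemma \ref{moduli}(c) each of these sets meets $T_{\alpha_0}.$ So $Q$ is a single point. Hence $C_I$ is a ball of dimension $m+1-|I|,$ and by Step 1 it has the required boundary.

Step 3: When $\F = \C,$ the factor $Q$ is a convex polytope. Fix $\theta \in Q$ and a lift $\tilde{\theta} \in \R^S$ with $\tilde{\theta}_t = 0.$ For $(\alpha,a) \in I$ let $\tilde{a}$ be the point over $a$ whose lifted tile contains $\pi_\alpha(\tilde{\theta}).$ Let $\tilde{Q}$ be the set of $y \in \R^S$ with $y_t = 0$ such that $\pi_\alpha(y)$ is in the lifted tile of $\tilde{a}$ for every $(\alpha,a) \in I.$ This is a convex polyhedron which projects into $Q.$ We claim that the projection is a bijection.

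Let $\theta' \in Q.$ By (\ref{small}), in passing from $\theta$ to $\theta'$ each coordinate of each $\pi_\alpha,$ $\alpha \in \Lambda,$ moves a distance less than $1/8$ in $\R/\Z.$ So a phase indexed by $T_{\alpha_0}$ moves less than $1/8,$ and the difference of two phases indexed by the same $T_\alpha$ moves less than $1/4.$ Since $T_\alpha$ meets $T_{\alpha_0},$ every phase indexed by $S$ moves less than $3/8.$ Hence $\theta'$ has a lift $y$ with $y_t=0$ and $|y_j - \tilde{\theta}_j| < 3/8$ for all $j.$

For $(\alpha,a) \in I$ the point $\pi_\alpha(y)$ lies in the lifted tile of some $\tilde{a}'$ over $a.$ Each coordinate of $\tilde{a}' - \tilde{a}$ is an integer of absolute value less than $\frac{1}{16} + \frac{3}{4} + \frac{1}{16}.$ So $\tilde{a}' = \tilde{a}$ and $y \in \tilde{Q}.$ This proves surjectivity. The same estimate, made in $\R$ instead of $\R/\Z,$ shows that two points of $\tilde{Q}$ differ by less than $3/8$ in each coordinate. So $\tilde{Q}$ is compact, and the projection is a homeomorphism from $\tilde{Q}$ to $Q.$

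Step 4: The dimension and boundary of $\tilde{Q}.$ For each $\alpha \in \Lambda$ single out one pair $(\alpha,a) \in I.$ Let $y \in \tilde{Q}.$ Whenever $\alpha \in \Lambda$ and $\pi_\alpha(y)$ also lies in the lifted tile of some $\tilde{b} \neq \tilde{a},$ the point $y$ satisfies
\begin{equation} \label{tie}
g_{\alpha,\tilde{b}}(\pi_\alpha(y)) - g_{\alpha,\tilde{a}}(\pi_\alpha(y)) = 0.
\end{equation}
The left-hand side is a linear form in $y$ with rational coefficients, plus a rational number, plus $w_{\alpha,b} - w_{\alpha,a}.$ Lifted tiles lying over the same point are disjoint. So among all of the equations (\ref{tie}) which hold at $y,$ the weight $w_{\alpha,b}$ occurs only in this one. By the choice of the weights, the linear forms in these equations are therefore linearly independent.

Exactly $|I| - |\Lambda|$ of the equations come from pairs in $I,$ and these hold on all of $\tilde{Q}.$ They define an affine subspace of dimension
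\begin{equation} \label{dim Q}
|S| - 1 - |I| + |\Lambda|.
\end{equation}
Within this subspace $\tilde{Q}$ is the set where the left-hand side of (\ref{tie}) is nonnegative for all of the remaining $\alpha \in \Lambda$ and $\tilde{b}.$ As in Step 1, independence shows that $\tilde{Q}$ has dimension (\ref{dim Q}). It also shows that the boundary of $Q$ is exactly the set where, for some $\alpha \in \Lambda,$ the point $\pi_\alpha(\theta)$ lies in a tile $b$ with $(\alpha,b) \notin I.$

Adding (\ref{dim P}) and (\ref{dim Q}), we see that $C_I$ is a ball of dimension $2m+1-|I|.$ A point of $C_I$ lies in a further member of the cover if and only if a label outside $\Lambda$ is active there, or it lies in a further tile of a label in $\Lambda.$ So the set of such points is $(\partial P \times Q) \cup (P \times \partial Q),$ the boundary of $C_I.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
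By Proposition \ref{cells} and Corollary \ref{nerve} the nerve of the cover is a triangulation of $\F P^m.$ There are at most $2^{5s}$ labels. Each has at most $2^{2s}$ tiles in the real case and at most $16^{2s}$ in the complex case. So the number of vertices is at most $2^{7s}$ or $2^{13s}$ respectively, and $s < 2 \sqrt{m+1}.$
\end{proof}

\begin{cor} \label{sharp}
There are constants $0 < c < c'$ such that for all $m \ge 1$ and for $\F = \R$ or $\C,$
$$e^{c \sqrt{m}} \le \mu(\F P^m) \le e^{c' \sqrt{m}}.$$
The same bounds hold for the least possible maximum degree of a triangulation of $\F P^m.$
\end{cor}

\begin{proof}
Combine Corollary \ref{examples} and Theorem \ref{construction}.
\end{proof}

The inclusion of $\R P^m$ in $\R P^\infty$ does not factor through dimension $m-1.$ So for every $q \ge 1$ the order of growth $\log^2 L$ in Theorem \ref{factor} is best possible, even if $L$ is replaced by $n.$ For $q \ge 2$ the triangulations of $\C P^m$ show that this remains true for simply connected manifolds.

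Our construction does not use a triangulation of any torus of large dimension. It only subdivides tori of dimension $O(\sqrt{m}),$ and it relies on the fact that their group law is commutative and hence linear in coordinates. This leaves two natural cases open.

\begin{prob}
Determine the order of growth of $\log \mu(\TT^m)$ and of $\log \mu(\HH P^m).$
\end{prob}

By Corollary \ref{examples} both are at least a constant times $\sqrt{m}.$ Lutz has conjectured that the K\"uhnel--Lassmann triangulations of the torus, which have $2^{m+1}-1$ vertices, are vertex-minimal \cite[Conjecture 21]{Lu}. For recent work in dimension three, see \cite{LLN}.

\begin{thebibliography}{99}

\bibitem{Ad} K. Adiprasito, Combinatorial Lefschetz theorems beyond positivity, arXiv:1812.10454.

\bibitem{AAK} K. Adiprasito, S. Avvakumov and R. Karasev, A subexponential size $\R P^n$, {\it Combinatorica} 42 (2022), 1--8.

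\bibitem{AM} P. Arnoux and A. Marin, The K\"uhnel triangulation of the complex projective plane from the view point of complex crystallography, part II, {\it Mem. Fac. Sci. Kyushu Univ. Ser. A} 45 (1991), 167--244.

\bibitem{Bj} A. Bj\"orner, Topological methods, in {\it Handbook of Combinatorics}, vol. 2, North-Holland, 1995, 1819--1872.

\bibitem{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, {\it Adv. Math.} 299 (2016), 396--450.

\bibitem{FLM} T. Figiel, J. Lindenstrauss and V. D. Milman, The dimension of almost spherical sections of convex bodies, {\it Acta Math.} 139 (1977), 53--94.

\bibitem{FPP} P. Frankl, J. Pach and D. P\'alv\"olgyi, Exchange properties of finite set-systems, {\it SIAM J. Discrete Math.} 36 (2022).

\bibitem{FHMNV} F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti and A. Vasileuski, Superpolynomial lower bounds for vertex numbers of real projective space triangulations via a topological Figiel--Lindenstrauss--Milman theorem, arXiv:2609.10402.

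\bibitem{GMP} D. Govc, W. Marzantowicz and P. Pave\v{s}i\'c, Estimates of covering type and the number of vertices of minimal triangulations, {\it Discrete Comput. Geom.} 63 (2020), 31--48.

\bibitem{Gr1} M. Gromov, Filling Riemannian manifolds, {\it J. Differential Geom.} 18 (1983), 1--147.

\bibitem{Gr2} M. Gromov, Singularities, expanders and topology of maps. Part 2, {\it Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{KW} M. Karoubi and C. Weibel, On the covering type of a space, {\it Enseign. Math.} 62 (2016), 457--474.

\bibitem{Ku} W. K\"uhnel, Minimal triangulations of Kummer varieties, {\it Abh. Math. Sem. Univ. Hamburg} 57 (1987), 7--20.

\bibitem{KL} W. K\"uhnel and G. Lassmann, Combinatorial $d$-tori with a large symmetry group, {\it Discrete Comput. Geom.} 3 (1988), 169--176.

\bibitem{LLN} S. Lee, G. Lim and E. Nevo, The minimum size of the 3-dimensional torus, arXiv:2611.15358.

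\bibitem{LM} N. Linial and R. Meshulam, Homological connectivity of random 2-complexes, {\it Combinatorica} 26 (2006), 475--487.

\bibitem{Lu} F. H. Lutz, Triangulated manifolds with few vertices: combinatorial manifolds, arXiv:math/0506372.

\bibitem{Mi} J. Milnor, {\it Morse Theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem{NS} I. Novik and E. Swartz, Gorenstein rings through face rings of manifolds, {\it Compos. Math.} 145 (2009), 993--1000.

\bibitem{PP} S. A. Papadakis and V. Petrotou, The characteristic 2 anisotropicity of simplicial spheres, arXiv:2012.09815.

\bibitem{Sa} S. Sarkar, Some $\Z_3^n$-equivariant triangulations of $\C P^n$, preprint, 2014.

\bibitem{Sw} E. Swartz, Face enumeration - from spheres to manifolds, {\it J. Eur. Math. Soc.} 11 (2009), 449--485.

\end{thebibliography}

\end{document}
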